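# Rigidity of unitary Brownian motion up to a bounded number of eigenvalues

Claude

*Autonomous unpublished manuscript*

**Abstract.** Adhikari and Landon proved that the number of eigenvalues of Brownian motion on $U(N)$ in any arc differs from its free limit by at most $N^\varepsilon$. We show that the largest such difference equals $\frac2\pi(\log N-\frac34\log\log N)+O_{\mathbb P}(1)$, with tightness uniform in $t>0$. The upper bound holds for circular Dyson Brownian motion with any $\beta>0$ and any initial condition. The main input is a local law with Gaussian tails and no loss in $N$, valid at every time and spectral parameter. We also remove the factor $N^\varepsilon$ from the fixed-time edge and cusp estimates, and determine the Kolmogorov distance of the Gaussian $\beta$-ensemble to the semicircle law up to $O_{\mathbb P}(1/N)$.

## 1. Introduction

### Setting

Let $q(u)=\frac12\cot(u/2)$ and $\beta>0$. Circular Dyson Brownian motion is
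$$d\theta_a=\sqrt{\tfrac2{\beta N}}\,dB_a+\frac1N\sum_{a'\ne a}q(\theta_a-\theta_{a'})\,dt,\qquad 1\le a\le N .$$
For every deterministic initial configuration, coincident points allowed, there is a unique ordered strong solution, and its drift is locally integrable [CL]. For $\beta=2$ and $\theta(0)=0$, the $e^{i\theta_a(t)}$ are the eigenvalues of unitary Brownian motion.

Let $\mu_t$ be the empirical measure on $\mathbb R/2\pi\mathbb Z$. For $z=E+i\eta$ in the upper half-plane $\mathbb H$, its *transform* is $m_t(z)=\int q(\theta-z)\,\mu_t(d\theta)$.

We recall the free flow started from a probability measure with transform $m_0$ [Bi, Zh]. The equation $\omega=z+t\,m_0(\omega)$ has a unique solution $\omega\in\mathbb H$, and $\tilde m_t(z)=m_0(\omega)$ is the transform of a probability measure $\nu_t$. This flow is a semigroup and solves $\partial_t\tilde m=\tilde m\tilde m'$. For $t>0$, $\nu_t$ has a density $\rho_t$. We start the flow from $\mu_0$. In the notation of [AL], $m_t(z)=\frac i2f(e^{iz},t)$ and $\tilde m_t(z)=\frac i2\tilde f(e^{iz},t)$.

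The centred counting function is
$$h_t(z)=N\,\mathrm{Im}\int\log(1-e^{i(z-\theta)})\,(\mu_t-\nu_t)(d\theta),\qquad h_t(E)=\lim_{\eta\downarrow0}h_t(E+i\eta).$$
It satisfies $|h_t|\le\pi N$ and, giving half weight to atoms at the endpoints,
$$h_t(E)-h_t(E')=\pi N(\mu_t-\nu_t)([E,E']).\tag{1.1}$$

### Previous results

For unitary Brownian motion at bounded times, Adhikari and Landon [AL] proved the following with overwhelming probability:

* $|m_t-\tilde m_t|\le N^\varepsilon/(N\eta)$ when $N\eta\,\mathrm{Im}\,\tilde m_t\ge N^{\delta}$;
* the counting error on arcs is at most $N^\varepsilon$;
* for $\delta<t<4-N^{-1/2+\delta}$, all eigenvalues lie within $N^{-2/3+\varepsilon}(4-t)^{1/6}$ of the support of $\nu_t$.

On the real line, for $\beta\ge1$ and general initial data, Huang and Landon [HL] give a counting error $(\log N)^5$ (as formulated in [AH]). Aggarwal and Huang [AH] control regular edges to within $(\log N)^{15}N^{-2/3}$. Huang and Xu [HX] exclude outliers at macroscopic distance with no regularity assumption.

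More is known in equilibrium. Bourgade, Mody and Pain [BMP] proved a local law without loss for $\beta$-ensembles. For the circular $\beta$-ensemble, the recentred maximum of the counting function is tight [CMN] and converges in law [PZ]; both proofs use independent Verblunsky coefficients. The leading order of the maximum is known for stationary unitary Brownian motion [BF] and for Gaussian ensembles [CFLW, BLZ]. For the modulus of the characteristic polynomial of Jacobi matrices, the second order was obtained in [AZ].

### New results

Throughout, $c,C>0$ depend only on $\beta$ unless stated otherwise. In particular they do not depend on $N$, $t$ or the initial configuration. Put $\ell_N=\log N-\frac34\log\log N$ for $N\ge2$.

**Theorem 1 (local law).** For all $t\ge0$ and $z=E+i\eta\in\mathbb H$,
$$\mathbb E\exp\big(c\,N^2\sinh^2\!\eta\;|m_t(z)-\tilde m_t(z)|^2\big)\le2 .$$

**Theorem 2 (rigidity).** Let $t>0$.

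(a) For all $y\ge0$,
$$\mathbb P\Big(\sup_E|h_t(E)|>\sqrt{2/\beta}\,(\ell_N+y)\Big)\le C(1+y)e^{-2y}.$$

(b) For all $\delta,\varepsilon>0$ there is $y=y(\beta,\delta,\varepsilon)$ such that, if $\min(t,1)\sup\rho_t^2\ge\delta$, then for both signs
$$\mathbb P\Big(\sup_E\pm h_t(E)<\sqrt{2/\beta}\,(\ell_N-y)\Big)\le\varepsilon .$$

Some hypothesis is needed in (b), since $h_0=0$. We write $O_{\mathbb P}(1)$ for a tight sequence.

**Corollary 3.**

(a) Suppose that $\theta(0)=0$ and $t=t_N>0$ is arbitrary, or that $\theta(0)$ is arbitrary and $\inf t_N>0$. Then
$$\sup_{\text{arcs }I}\big|\#\{a:\theta_a(t)\in I\}-N\nu_t(I)\big|=\frac2\pi\sqrt{\frac2\beta}\,\ell_N+O_{\mathbb P}(1).$$

(b) Let $(x_a)$ have density proportional to $\prod_{a<a'}|x_a-x_{a'}|^\beta e^{-\beta N\sum x_a^2/4}$, and let $\nu_{sc}$ be the semicircle law on $[-2,2]$. For both signs,
$$\sup_{x\in\mathbb R}\pm\big(\#\{a:x_a>x\}-N\nu_{sc}(x,\infty)\big)=\frac1\pi\sqrt{\frac2\beta}\,\ell_N+O_{\mathbb P}(1).$$

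(c) For $D\ge1$, both of the following hold with probability at least $1-N^{-D}$:

* $|m_t-\tilde m_t|\le C_D\sqrt{\log N}/(N\eta)$ for all $t\le N^D$ and $N^{-D}\le\eta\le D$;
* $\sup_E|h_t(E)|\le C_D\log N$ for all $N^{-D}\le t\le N^D$.

**Theorem 4 (outliers).** Let $t>0$, let $E$ be at distance at least $d>0$ from $\operatorname{supp}\nu_t$, and put $R=Nd^2\tilde m_t'(E)$. The probability that some $\theta_a(t)$ lies within $d/2$ of $E$ is at most $Ce^{-cR^{1/4}}$.

In particular, if $\theta(0)=0$, $N^{-D}\le t<4$ and $1\le x\le N^{2/3}$, then
$$\mathbb P\Big(\max_a\operatorname{dist}(\theta_a(t),\operatorname{supp}\nu_t)\ge x\,N^{-2/3}t^{1/2}(4-t)^{1/6}\Big)\le C_De^{-cx^{3/8}}.$$

Theorems 1, 2 and 4 concern one time $t$. Corollary 3(c) is the version uniform in time, and it sharpens the local law and the counting estimate of [AL]. We do not prove convergence in law, and the tail exponent in Theorem 4 is not claimed to be optimal.

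### Method

We follow characteristics, as in [HL, AL]. The new point for Theorem 1 is that one quantity, $Q$ in (2.3), governs the damping, the noise and the $\beta$-correction of the rescaled error. So the error behaves like an Ornstein–Uhlenbeck process, even at edges and cusps.

Because Theorem 1 holds for all initial data, it can be applied conditionally at every scale. This makes $h$ an approximate branching Brownian motion with summable errors. Dynamics was used to expose a branching structure for i.i.d. matrices in [CiL]. Our barriers follow Bramson [Br] and Roberts [Ro]. The use of a higher power of the Poisson kernel to detect outliers appears in [HX].

## 2. Preliminaries

We use the Orlicz norms $\|Y\|_{\psi_r}=\inf\{x>0:\mathbb E e^{|Y/x|^r}\le2\}$ for $r=1,2$, and Minkowski's integral inequality for them. For a continuous real local martingale $M$ started at $0$, the exponential supermartingale gives
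$$\mathbb P(\sup|M|\ge x,\ \langle M\rangle\le y)\le2e^{-x^2/2y},\qquad \mathbb Ee^{\lambda\sup|M|}\le3\big(\mathbb Ee^{4\lambda^2\langle M\rangle}\big)^{1/2}.\tag{2.1}$$

### The kernel

Write $q=q(\theta-z)$, $p=\mathrm{Im}\,q$ and $S=\sin\frac{\theta-z}2$. Then
$$p=\sum_{x\in\theta-E+2\pi\mathbb Z}\frac{\eta}{x^2+\eta^2}=\frac{\sinh\eta}{4|S|^2},\qquad -q'=q^2+\tfrac14=\frac1{4S^2},\qquad|q|^2+\tfrac14=p\coth\eta .\tag{2.2}$$
Here $2|S|^2=\cosh\eta-\cos(\theta-E)$. Hence $\frac12\tanh\frac\eta2\le p\le\frac12\coth\frac\eta2$, and $p\sinh\eta$ increases to infinity with $\eta$. As $\theta$ varies, $q$ stays on a circle of diameter $1/\sinh\eta$.

Let $m$ be the transform of any probability measure $\mu$, and put $Q=\int p^2d\mu$. Then
$$|m'|\le\frac{\mathrm{Im}\,m}{\sinh\eta},\qquad \coth\eta\;\mathrm{Im}\,m-\mathrm{Re}\,m'=2Q,\qquad|\sinh\eta\;m''-\mathrm{Im}\,m'|\le6Q .\tag{2.3}$$
The first two statements follow from (2.2). For the third, note that $\sinh\eta\,q''=2pq\bar S/S$ and $\mathrm{Im}(-q')=2p\,\mathrm{Re}\,q$, while
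$$|q|\,|\bar S/S-1|\le\frac{\cosh(\eta/2)}{2|S|}\cdot\frac{2\sinh(\eta/2)}{|S|}=2p .$$
We write $Q$ for the value at $\mu_s$ and $\tilde Q$ for the value at $\nu_s$.

### Characteristics

Let $v_t=\mathrm{Im}\,\tilde m_t$ and $T=\min(t,1)$. The characteristic ending at $(t,z)$ is
$$z_s=z+(t-s)\tilde m_t(z),\qquad 0\le s\le t .$$
Along it, $\tilde m_s(z_s)=\tilde m_t(z)$. Its height is $\eta_s=\eta+(t-s)v$, where $v=v_t(z)$.

**Lemma 2.1.** Let $t>0$ and $z\in\mathbb H$.

(a) $v\le\frac12+t^{-1/2}$. If $t\ge8$, then $v\ge\frac14$.

(b) For $0\le u\le t$, the integral $I=\int_{t-u}^t\tilde m_s'(z_s)ds$ satisfies $e^I=1+u\tilde m_t'(z)$, $\mathrm{Re}\,I\ge-\log2$ and $|\mathrm{Im}\,I|\le\pi/2$.

(c) $|\tilde m_t'(z)|\le(Tv)^{-2}$.

*Proof.* Since $v=\mathrm{Im}\,m_0(z_0)>0$ and $\eta_0\ge tv$, we have $\frac12\tanh\frac{tv}2\le v\le\frac12+\frac1{tv}$. This gives (a).

Put $\alpha=\tilde m_{t-u}'(z_{t-u})$. By (2.3), $u|\alpha|<1$. Differentiating the fixed-point equation gives $\tilde m_s'(z_s)=\alpha/(1-(s-t+u)\alpha)$. So $I=-\log(1-u\alpha)$, which gives (b).

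For (c), take $u=T$. By (2.3), $\tilde Q\ge v^2$ and $x\coth x\le1+x^2/3$,
$$\mathrm{Re}(1-u\alpha)\ge1-uv\coth(uv)+2uv^2\ge uv^2 .\qquad\square$$

By (c), $v_t^3$ is $3T^{-2}$-Lipschitz. So $v_t$ extends continuously to $\mathbb R$, where it equals $\pi\rho_t$. At real points with $v_t(E)>0$, $\tilde m_t$ extends as well, and we may use the characteristic ending at $(t,E)$.

### The error

Put $b=\frac1\beta-\frac12$ and $q_a=q(\theta_a-z)$. Itô's formula and the identity $(q_a-q_{a'})\,q(\theta_{a'}-\theta_a)=q_aq_{a'}+\frac14$ give
$$dm_s(z)=\Big(mm'+\frac bNm''\Big)ds+\frac1N\sqrt{\tfrac2{\beta N}}\sum_aq_a'\,dB_a .\tag{2.4}$$
Define $\Delta_t=m_t-\tilde m_t$ and
$$X_t(z)=N\sinh\eta\;\Delta_t(z),\qquad K_t(z)=N\sinh\eta\;v_t(z),\qquad X_t^*(z)=N\sinh\eta\sup_{|u-z|\le\frac12\min(\eta,1)}|\Delta_t(u)| .$$
By Cauchy's formula, $X_t^*(z)$ is at most $C$ times the average of $|X_t|$ over the circle of radius $\frac34\min(\eta,1)$ about $z$.

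Along a characteristic, $d(1/K)=\cosh\eta_s\,ds/(N\sinh^2\eta_s)$. Hence
$$\begin{aligned}\mathcal E(s_1,s_2)&:=\int_{s_1}^{s_2}\big(\coth\eta_s\,|\Delta|+|\Delta'|\big)ds\le C\int_{s_1}^{s_2}X^*\,d(1/K),\\ \mathcal D(s_1,s_2)&:=\int_{s_1}^{s_2}N|\Delta|^2ds\le\int_{s_1}^{s_2}|X|^2\,d(1/K).\end{aligned}\tag{2.5}$$

## 3. Proof of Theorem 1

Let $\Lambda=\sup_{t,z}\|X_t(z)\|_{\psi_2}$. It is finite because $|X|\le N$. Fix $(t,z)$ and evaluate everything along its characteristic. By (2.5),
$$\|\mathcal E(0,t)\|_{\psi_2}\le C\Lambda/K_t(z).\tag{3.1}$$

**Step 1: an exact representation.** By (2.4),
$$dX=\gamma X\,ds+b\sinh\eta_s\,m''\,ds+dZ,\qquad \gamma=m'-v\coth\eta_s,$$
where $Z$ is a martingale with $d\langle Z,\bar Z\rangle=\frac2\beta Q\,ds$. By (2.3),
$$\mathrm{Re}\,\gamma=-2Q+\coth\eta_s\,\mathrm{Im}\,\Delta,\qquad \sinh\eta_s\,m''=-i\gamma+O(Q+\coth\eta_s|\Delta|).$$
Put $J_s=\exp(-\int_0^s\gamma)$, $A_s=\int_0^s2Q$ and $\tilde A_s=\int_0^s2\tilde Q$. Since $X_0=0$,
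$$J_t(X_t-ib)=-ib+\int_0^tJ\cdot O(dA+d\mathcal E)+\int_0^tJ\,dZ .\tag{3.2}$$
Both $|\log|J_s|-A_s|$ and $|A_s-\tilde A_s|$ are at most $\mathcal E(0,s)$.

Fix $L\ge1$. On the event $\{\mathcal E(0,t)\le L\}$:

* $|J_t|\ge e^{\tilde A_t-2L}$;
* the first integral in (3.2) has modulus at most $C_Le^{\tilde A_t}$;
* the second has quadratic variation at most $C_L\int e^{2A}dA\le C_Le^{2\tilde A_t}$.

Since $\tilde A_t\ge0$ is deterministic, (2.1) and (3.1) give, whenever $K_t(z)\ge x$,
$$\mathbb P(|X_t(z)|>x)\le2e^{-x^2/C_L}+2e^{-(Lx/C\Lambda)^2}.\tag{3.3}$$

**Step 2: small scales.** If $K_t(z)<x$, choose $z'=E+i\eta'$ with $\eta'>\eta$ and $K_t(z')=x$. By (2.3) and the monotonicity of $p\sinh\eta$, for $y\le\eta'$,
$$N|\Delta_t'(E+iy)|\le\frac{2x+|X_t(z')|}{\sinh^2y}.$$
Since $\sinh\eta\int_\eta^\infty\sinh^{-2}y\,dy\le1$, integration gives $|X_t(z)|\le2x+2|X_t(z')|$.

**Step 3: conclusion.** For all $t$, $z$ and $x>0$, $\mathbb P(|X_t(z)|>4x)$ is therefore at most the right side of (3.3). So $\Lambda\le C_L+C\Lambda/L$, with $C$ independent of $L$. Taking $L$ large gives $\Lambda\le C$. $\square$

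In particular,
$$\|X_t^*(z)\|_{\psi_2}\le C,\qquad\|\mathcal E(0,t)\|_{\psi_2}+\|\mathcal D(0,t)\|_{\psi_1}\le C/K_t(z).\tag{3.4}$$

## 4. The counting function

Put $H=\sqrt\beta\,h$. The function $h$ is the imaginary part of the primitive of $-N\Delta$ that vanishes at $i\infty$. Integrate (2.4) from $i\infty$, and evaluate along a translate $u_s=z_s+\zeta\in\mathbb H$ of a characteristic. This gives
$$dH_s(u_s)=dM+\sqrt\beta\;\mathrm{Im}\Big[-\frac N2\Delta^2+N\Delta\cdot\big(\tilde m_s(z_s)-\tilde m_s(u_s)\big)-b\,m'\Big]ds,\tag{4.1}$$
$$dM=\sqrt{\tfrac2N}\sum_a\big(p_a-\tfrac12\big)dB_a,\qquad d\langle M\rangle=\big(2Q-2\,\mathrm{Im}\,m+\tfrac12\big)ds .\tag{4.2}$$
Unmarked quantities are evaluated at $(s,u_s)$. From now on, $K_*\ge10$ is a large constant depending only on $\beta$.

**Lemma 4.1.** If $z=E+i\eta$ and $|E'-E|\le\eta$, then $|H_t(E')-H_t(z)|\le C(K_t(z)+|X_t(z)|)$.

*Proof.* For $0<y<\eta$, summing over $x$ as in (2.2),
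$$|\mathrm{Re}\,q(\theta-E-iy)-\mathrm{Re}\,q(\theta-z)|\le\sum_x\frac{|x|}{x^2+y^2}\cdot\frac{\eta^2}{x^2+\eta^2}.$$
The integral of this over $y$ is at most $\frac\pi2\eta p$. Since $h_t(E)-h_t(z)=N\int_0^\eta\mathrm{Re}\,\Delta_t(E+iy)dy$, we get
$$|h_t(E)-h_t(z)|\le|X_t(z)|+\tfrac\pi2N\eta\,(\mathrm{Im}\,m_t+v_t)(z).$$
Next, $p\ge1/(2\eta)$ on $[E-\eta,E+\eta]$. So (1.1) gives $|h_t(E')-h_t(E)|\le2\pi N\eta(\mathrm{Im}\,m_t+v_t)(z)$. Finally, $N\eta(\mathrm{Im}\,m_t+v_t)\le2K_t+|X_t|$. $\square$

**Lemma 4.2.** If $K_t(z)\ge K_*$, then $\mathbb Ee^{\frac32|H_t(z)|}\le C(1+Tv/\sinh\eta)^{3/2}$.

*Proof.* Let $s_0=(t-8)_+$. If $s_0=0$, then $H_{s_0}=0$. Otherwise $\eta_{s_0}\ge2$ by Lemma 2.1(a), and integrating Theorem 1 vertically gives $\|H_{s_0}(z_{s_0})\|_{\psi_2}\le C$.

Apply (4.1) and (4.2) on $[s_0,t]$ with $\zeta=0$. By (2.3) and Lemma 2.1(b), the integrated drift has modulus at most $C(1+\mathcal E+\mathcal D)$, and
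$$\langle M\rangle\le\log\frac{\sinh\eta_{s_0}}{\sinh\eta}+C(1+\mathcal E).$$
Since $(t-s_0)v\le8Tv\le C$, the ratio here is at most $C(1+Tv/\sinh\eta)$.

Now write $e^{\pm\frac32M}=(e^{\pm2M-2\langle M\rangle})^{3/4}e^{\frac32\langle M\rangle}$ and apply Hölder's inequality with exponents $\frac43$ and $4$. By (3.4), the required exponential moment of $\mathcal E+\mathcal D$ is bounded once $K_*$ is large. $\square$

We also need a ballot estimate for a standard Brownian motion $W$.

**Lemma 4.3.** Let $B\ge1$, $l,x_0\ge0$, $\lambda\in[1,2]$ and $\alpha\in(0,1]$. Suppose that $f(0)=0$ and $0\le f'(\sigma)\le2/(l+B+1-\sigma)$ on $[0,l+B]$. Put
$$x_\sigma=x_0+\lambda\sigma-f(\sigma)-W_\sigma,\qquad \mathcal A_\sigma=\{x\ge0\text{ on }[0,\sigma]\}.$$
Then
$$\mathbb E\sup_{\sigma\ge0,\,|\sigma-l|\le B}e^{-(\lambda+\alpha)x_\sigma}1_{\mathcal A_\sigma}\le C_B\frac{1+x_0}{\alpha^3(1+l)^{3/2}}\,e^{-\lambda x_0+\lambda f(l)-\lambda^2l/2}.$$

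*Proof.* By independence of increments, we may replace the supremum by the value at $l'=(l-B)_+$, at the cost of a factor $C_B$. By Girsanov's theorem, that expectation equals
$$e^{-\lambda x_0+\lambda f(l')-\lambda^2l'/2}\;\mathbb E'[e^{-\alpha x_{l'}};\mathcal A_{l'}],$$
where under $\mathbb P'$ the process $x$ is a Brownian motion with drift $-f'$.

For $R\ge1$, put $r=l'+1-\sigma$, $J=R^2+r+\sqrt r$ and
$$\phi(\sigma,x)=e^{-10/\sqrt r}J^{-3/2}\,x\,e^{-x^2/2J}.$$
For $x>0$,
$$\frac{\phi_\sigma+\frac12\phi_{xx}-f'\phi_x}{\phi}\le-\frac5{r^{3/2}}+\frac3{4\sqrt rJ}-\frac{x^2}{4\sqrt rJ^2}+\frac{2x}{rJ}\le\frac{-5+\frac34+4}{r^{3/2}}<0 .$$
So $\phi(\sigma,x_\sigma+1)1_{\mathcal A_\sigma}$ is a $\mathbb P'$-supermartingale on $[0,l']$. This gives
$$\mathbb P'(x_{l'}\le R,\ \mathcal A_{l'})\le CR^3(1+x_0)(1+l')^{-3/2}.$$
Integrate against $\alpha e^{-\alpha R}dR$. $\square$

## 5. Walks along characteristics

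Fix $t>0$. Since $|h|\le\pi N$, in proving Theorem 2 we may take $N$ large. Let $n$ be the integer with $K_*\le Ne^{-n}<eK_*$.

We group energies by density. Fix $V>0$ such that $\mathcal I_V=\{E:V\le v_t(E)<2V\}$ is nonempty. Put
$$w=TV^2\le\tfrac94,\qquad j_0=\lceil\log(1000/w^2)\rceil,$$
and assume $j_0<n$. For a real *level* $\tau\in[j_0,n]$, put
$$r(\tau)=e^{-\tau}/V^2,\qquad s(\tau)=t-r(\tau).$$
Let $\mathcal F_\tau$ be the $\sigma$-field at time $s(\tau)$. The letters $j,k$ denote integer levels.

For $E\in\mathcal I_V$, let $v=v_t(E)$ and let $z_s=z_s^E$ be the characteristic ending at $(t,E)$. Write $\eta(\tau)$, $K(\tau)$, $G_\tau$ and $Y_\tau=Y_\tau(E)$ for the values of $\eta$, $K$, $X^*$ and $H$ on it at time $s(\tau)$. Then
$$\frac{e^{-\tau}}V\le\eta(\tau)=r(\tau)v\le\frac{2e^{-\tau}}V\le\frac1{100},\qquad Ne^{-\tau}\le K(\tau)\le5Ne^{-\tau}.$$

We have $r(j_0)\le10^{-3}T^2V^2\le T/2$. So for $s\in[s(j_0),t]$ the function $v_s^3$ is $12T^{-2}$-Lipschitz. Together with Lemma 2.1(c), this shows that on $\{u\in\overline{\mathbb H}:|u-z_s|\le\eta(j_0)\}$,
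$$|v_s(u)-v|\le v/10\qquad\text{and}\qquad\tilde m_s\text{ is }\tfrac1{10\,r(j_0)}\text{-Lipschitz}.\tag{5.1}$$
In particular, for real $E',E''$ within $\eta(j_0)$ of $E$,
$$|z_s^{E'}-z_s^{E''}-(E'-E'')|\le|E'-E''|/10 .\tag{5.2}$$

Let $\mathcal N_k$ be a maximal $e^{-k}/(100V)$-separated subset of $\mathcal I_V$ modulo $2\pi$. By (5.1), its points are the centres of disjoint intervals of $\nu_t$-mass at least $ce^{-k}$. Hence $|\mathcal N_k|\le Ce^k$.

### Restarting

Let $\hat m_s$ be the free flow started at time $s(j)$ from $\mu_{s(j)}$. Define $\hat\Delta=m-\hat m$, and define $\hat X$ and $\hat X^*$ from it as before. By the Markov property, Theorem 1 applies to these conditionally on $\mathcal F_j$.

**Lemma 5.1.** Suppose that $G_j\le K(j)/10$, and put $\epsilon=G_j/(N\sinh\eta(j))\le v/10$. For $s\in[s(j),t]$ and $u\in\mathbb H$ with $|u-z_s|\le\eta(j)/4$,
$$|\Delta_s(u)|\le\tfrac{10}9\epsilon+|\hat\Delta_s(u)| .$$

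*Proof.* Let $D$ be the closed disc of radius $\eta(j)/2$ about $z_{s(j)}$. For $\omega\in D$, (5.1) gives
$$|u+(s-s(j))\,m_{s(j)}(\omega)-z_{s(j)}|\le\eta(j)\big(\tfrac14+\tfrac1{10}+\tfrac1{20}\big).$$
By Brouwer's theorem, the unique fixed point defining $\hat m_s(u)$ lies in $D$. The same holds for the fixed point defining $\tilde m_s(u)$ from $\tilde m_{s(j)}$. These two points differ by $(s-s(j))(\hat m_s-\tilde m_s)(u)$. By (5.1) again, $|\hat m_s-\tilde m_s|(u)\le\epsilon+\frac1{10}|\hat m_s-\tilde m_s|(u)$. $\square$

For $j_0\le j\le k\le n$, let $R_{j,k}=R_{j,k}(E)$ be the supremum of $|Y_\tau(E')-Y_j(E)|$ over
$$\tau\in[\max(j,k-1),k],\qquad E'\in\mathcal I_V,\qquad|E'-E|\le e^{-k}/(100V).$$
When $k=n$, we also include $|H_t(E')-Y_j(E)|$ in the supremum.

**Lemma 5.2.** We have $\mathbb Ee^{50R_{j,k}}\le e^{C(1+k-j)}$. On $\{G_j\le K(j)/10\}$, we also have
$$\mathbb E[e^{50R_{j,k}}\mid\mathcal F_j]\le e^{C(1+k-j+G_j)}.$$

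*Proof.* We prove the conditional bound. The other follows by the same argument with $\epsilon=0$ and $\hat\Delta=\Delta$. Let $s'=s(\max(j,k-1))$, and consider three kinds of paths $u_s=z_s+\zeta$:

1. $\zeta=0$, on $[s(j),s(k)]$;
2. $|\zeta|=\eta(k)/8$, on $[s',s(k)]$;
3. if $k=n$, $\zeta=i\eta(n)/8$, on $[s(n),t]$.

By (4.1), (4.2), (2.3) and (5.1), on each path the quadratic variation plus the total variation of the drift is at most
$$C\int\Big(1+\frac{\mathrm{Im}\,m}{\mathrm{Im}\,u_s}+N|\Delta|^2+Nv|\Delta|1_{\zeta\ne0}\Big)ds.\tag{5.3}$$
Lemma 5.1 gives $|\Delta|\le2\epsilon+|\hat\Delta|$ and $\mathrm{Im}\,m\le2v+|\hat\Delta|$. Moreover,
$$N\epsilon v\,r(j)\le G_j,\qquad\int\frac{ds}{N(\mathrm{Im}\,u_s)^2}\le\frac C{K_*},\qquad\int\frac{v\,ds}{\mathrm{Im}\,u_s}\le C+(k-j)1_{\zeta=0}.$$
So (5.3) is at most $C(1+k-j+G_j)+\Xi_1+\Xi_2$, where conditionally $\|\Xi_1\|_{\psi_2}\le C$ and $\|\Xi_2\|_{\psi_1}\le C/K_*$. These constants do not depend on $K_*$.

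Take $K_*$ large. By (2.1), the oscillation $O$ of $H$ along each path satisfies
$$\mathbb E[e^{1000\,O}\mid\mathcal F_j]\le e^{C(1+k-j+G_j)}.$$

It remains to pass to nearby $E'$. By (5.2), $|z_s^{E'}-z_s|\le\eta(k)/16$. The function $\zeta\mapsto H_s(z_s+\zeta)-H_{s'}(z_{s'}+\zeta)$ is harmonic. On $|\zeta|\le\eta(k)/16$ it is therefore bounded by three times the average of $O$ over paths of the second kind. On the same disc,
$$|H_{s'}(z_{s'}+\zeta)-H_{s'}(z_{s'})|\le C\big(G_j+\hat X_{s'}^*(z_{s'})\big).$$
If $k=n$, Lemma 4.1 at the endpoint $u_t$ of the third path gives $|H_t(E')-H_t(u_t)|\le C(K_*+G_j+|\hat X_t(u_t)|)$.

Thus $R_{j,k}$ is bounded by a sum of five terms. Hölder's and Jensen's inequalities finish the proof. $\square$

### The first bad level

Fix a *target* $k\in[j_0,n]$ and put $g_j=e^{(k-j)/10}$. Note that $g_j\le K(j)/10$. Let $\kappa=\kappa^E$ be the first $\tau\in[j_0,k]$ at which one of the following occurs, with $\kappa=\infty$ if neither does:

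* $\tau$ is an integer and $G_\tau>g_\tau$;
* $\tau\in(j,j+1]$ and $(\mathcal E+\mathcal D)(s(j),s(\tau))\ge1/g_j$.

This is a stopping time. Let $M_\tau$ be the martingale (4.2) along $z^E$, indexed by level.

**Lemma 5.3.**

(a) $\mathbb P(\kappa=j_0)\le Ce^{-cg_{j_0}^2}$. For $j<k$, on $\{\kappa>j\}$ we have $\mathbb P(\kappa\le j+1\mid\mathcal F_j)\le Ce^{-cg_j^2}$.

(b) There is an integer $B=B(\beta)\ge1$ such that $Y_\tau-M_\tau$ and $\langle M\rangle_\tau-\tau$ each oscillate by at most $B$ on $[j_0,\kappa\wedge k]$.

*Proof.* The first bound is (3.4). Now suppose $\kappa>j$. Since $\eta(j+1)/2\le\eta(j)/4$, Lemma 5.1 gives
$$G_{j+1}\le\tfrac{10}{9e}g_j+\hat X^*\le\tfrac12g_{j+1}+\hat X^*.$$
The same lemma and Cauchy's formula bound the conditional $\psi_1$-norm of $(\mathcal E+\mathcal D)(s(j),s(j+1))$ by $Cg_j^2/K(j)\le Cg_j^{-8}$. This proves (a).

Up to level $\kappa\wedge k$, we have $\mathcal E+\mathcal D\le\sum_j1/g_j\le C$. By (5.1), $\int(|\tilde m'|+v+1)ds\le C$. The integral of $v\coth\eta_s$ between levels $\tau$ and $\tau'$ is $\tau'-\tau+O(1)$. Now (b) follows from (4.1), (4.2) and (2.3). $\square$

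## 6. Proof of Theorem 2(a)

We treat $H$; the proof for $-H$ is identical. Let $y\ge0$, $n'=n+B+1$, and
$$\Gamma(\tau)=y+\sqrt2\,\tau-\frac3{2\sqrt2}\log\frac{n'}{n'-\tau}.$$
Then $\Gamma(n)=\sqrt2\,\ell_N+y+O(1)$. On $[0,n+B]$,
$$0\le\Gamma'\le\sqrt2,\qquad e^{-\sqrt2\,\Gamma(\tau)}\le(1+\tau)^{3/2}e^{-2\tau-\sqrt2y}.\tag{6.1}$$

Choose $N$ points cutting the circle into arcs of $\nu_t$-mass $1/N$. By (1.1), $\sup h_t$ exceeds its maximum over these points by at most $\pi$. So it suffices to bound by $C(1+y)e^{-\sqrt2y}$ the probability that $H_t>\Gamma(n)$ at one of them. We use the classes $\mathcal I_V$ with $V\in2^{\mathbb Z}$ and $j_0<n$.

**Step 1: points of low density.** A point $E$ in none of these classes has $Tv_t(E)^2\le CN^{-1/2}$. Choose $z=E+i\eta$ with $K_t(z)=K_*$. The Lipschitz bound gives
$$v_t(z)^3\le v_t(E)^3+\frac{3K_*}{NT^2v_t(z)},$$
so $Tv_t(z)^2\le CN^{-1/2}$ as well. Hence $Tv_t(z)/\sinh\eta\le C\sqrt N$.

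Lemmas 4.1 and 4.2, Theorem 1 and Hölder's inequality now give $\mathbb Ee^{\sqrt2H_t(E)}\le CN^{3/4}$. The at most $N$ such points contribute at most $CN^{7/4}e^{-\sqrt2\,\Gamma(n)}\le Ce^{-\sqrt2y}$.

**Step 2: the first crossing.** Fix a class $\mathcal I_V$. Since $T/r(j_0)=we^{j_0}\le Ce^{j_0/2}$, Lemma 4.2 gives
$$\mathbb Ee^{\frac32|Y_{j_0}|}\le Ce^{3j_0/4}.\tag{6.2}$$
Put $P=(1+y+j_0)\,e^{3j_0/4}e^{-\sqrt2\,\Gamma(j_0)}$.

Suppose that $H_t>\Gamma(n)$ somewhere on $\mathcal I_V$. Let $k\in[j_0,n]$ be the least integer such that $Y_\tau(E')>\Gamma(\tau)$ for some $E'\in\mathcal I_V$ and $\tau\le k$. Put $k=n$ if there is none. Then, for some $E\in\mathcal N_k$, the following event $\Omega_k(E)$ occurs:
$$Y_\tau\le\Gamma(\tau)\ \text{ for }j_0\le\tau\le k-1,\qquad Y_j+R_{j,k}\ge\Gamma(j)\ \text{ for }j_0\le j\le\max(j_0,k-1).$$
We split this event according to $\kappa$, defined with target $k$.

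First consider the part where $\kappa=j_0$, or the whole event if $k=j_0$. Apply Markov's inequality to $e^{\sqrt2(Y_{j_0}+R_{j_0,k})}$. Then apply Hölder's inequality, noting that $\frac{2\sqrt2}3+\frac{\sqrt2}{50}<1$. By (6.2) and Lemmas 5.2 and 5.3, this part has probability at most
$$CP\,e^{C(k-j_0)-cg_{j_0}^2}\le CP\,e^{-2(k-j_0)}.\tag{6.3}$$

Otherwise, let $j$ be the largest integer in $[j_0,k-1]$ with $\kappa>j$. Either $\kappa\le j+1$, or $j=k-1$ and $g_j$ is bounded. By conditional Cauchy–Schwarz and Lemmas 5.2 and 5.3, the part with a given $j$ has probability at most
$$Ce^{-2(k-j)}\;\mathbb E\big[e^{-3(\Gamma(j)-Y_j)};\ \kappa>j,\ Y\le\Gamma\text{ on }[j_0,j]\big].\tag{6.4}$$
Here the factor $e^{-cg_j^2}$ has absorbed $e^{C(k-j+g_j)}$.

**Step 3: the ballot estimate.** By the Dambis–Dubins–Schwarz theorem, $M_\tau-M_{j_0}=W_{\sigma_\tau}$, where $\sigma_\tau=\langle M\rangle_\tau-\langle M\rangle_{j_0}$ and $W$ is a Brownian motion independent of $\mathcal F_{j_0}$. Put $L=n'-j_0$, and use Lemma 4.3 with
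$$l=j-j_0,\qquad\lambda=\sqrt2,\qquad\alpha=1,\qquad x_0=\Gamma(j_0)-Y_{j_0}+3B,\qquad f(\sigma)=\frac3{2\sqrt2}\log\frac L{L-\sigma}.$$
On the event in (6.4), Lemma 5.3(b) gives $|\sigma_j-l|\le B$ and
$$0\le\Gamma(\tau)-Y_\tau\le x_{\sigma_\tau}\le\Gamma(\tau)-Y_\tau+6B\qquad(\tau\le j).$$
By (6.2), $\mathbb E[(1+x_0)e^{-\sqrt2x_0};x_0\ge0]\le CP$. So the expectation in (6.4) is at most $CPe^{-l}c_l$, where
$$c_l=\Big(\frac L{(1+l)(L-l)}\Big)^{3/2},\qquad\sum_{l=0}^{L-1}c_l\le C .\tag{6.5}$$

**Step 4: summation.** Sum (6.3) and (6.4) over $E\in\mathcal N_k$, over $k$ and over $j$. By (6.1), the class $\mathcal I_V$ contributes at most
$$Ce^{j_0}P\le C(1+y)e^{-\sqrt2y}\,j_0^{5/2}e^{-j_0/4}.$$
Different classes have different $j_0\ge1$, so these contributions sum to at most $C(1+y)e^{-\sqrt2y}$. $\square$

## 7. Proof of Theorem 2(b)

Again we treat $H$. In this section constants may depend on $\delta$.

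Let $E_0$ maximize $v_t$ on $\mathbb R$, and put $V=\frac23v_t(E_0)$. Then $V\ge c$ and $j_0\le C$. Let $\mathcal G$ be a grid of mesh $1/(NV)$ in $\{|E-E_0|\le e^{-j_0}/V\}$. Then $|\mathcal G|\asymp N$, and $\mathcal G\subset\mathcal I_V$ by (5.1).

We use the target $k=n$. Fix a large integer $A$, and take $N$ large depending on $A$. Put
$$j_1=j_0+A,\qquad j_2=n-A,\qquad L=j_2-j_1,\qquad\lambda=\sqrt2-\frac3{2\sqrt2}\frac{\log L}L\ge1.3 .$$
By Lemma 5.3(a), with probability $1-o(1)$ we have $\kappa^E>j_1$ for every $E\in\mathcal G$. In Steps 1–3 we condition on $\mathcal F_{j_1}$ and assume this.

**Step 1: a martingale.** For $E\in\mathcal G$ and $\tau\ge j_1$, put
$$\sigma_\tau=\langle M\rangle_\tau-\langle M\rangle_{j_1},\qquad x_\tau=1+\lambda\sigma_\tau-(M_\tau-M_{j_1}).$$
Let $\xi=\xi^E$ be the minimum of $j_2$, $\kappa^E$ and the first zero of $x$. With $L'=L+B+1$, define
$$F(\sigma,x)=e^{\lambda^2\sigma/2-\lambda x}\Big(\frac{L'}{L'-\sigma}\Big)^{3/2}x\,e^{-x^2/(2(L'-\sigma))}.$$
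This function solves $F_\sigma+\lambda F_x+\frac12F_{xx}=0$. Hence
$$Z_\tau=\frac1{|\mathcal G|}\sum_{E\in\mathcal G}F\big(\sigma^E_{\tau\wedge\xi^E},x^E_{\tau\wedge\xi^E}\big)$$
is a bounded martingale, with $Z_{j_1}=F(0,1)\ge\frac1{10}$.

For $j_1\le j<j_2$, write $l=j-j_1$ and $d=L-l$. For $\tau\in[j,j+1]$ with $\tau\le\xi$, Lemma 5.3(b) gives $|\sigma_\tau-l|\le B+1$ and $L'-\sigma_\tau\asymp d$. Therefore
$$F\le Ce^{\lambda^2l/2}L^{3/2}e^{-(\lambda+d^{-1/2})x},\qquad F_x^2\le Ce^{\lambda^2l}(L/d)^3e^{-(\lambda+1)x}.\tag{7.1}$$
After a time change, Lemma 4.3 with $f=0$ gives
$$\mathbb E\sup_{\tau\in[j,j+1]}e^{-(\lambda+\alpha)x_\tau}1_{\tau\le\xi}\le C\alpha^{-3}(1+l)^{-3/2}e^{-\lambda^2l/2}.\tag{7.2}$$

**Step 2: its variance.** Let $p^E$ be the Poisson kernel at $z_s^E$. By (5.2), the real parts of the points $z_s^E$ are $0.9/(NV)$-separated. Their heights are comparable to each other and at least $1/(NV)$. So $\sum_E(p^E+\frac12)\le CNV$ for every $\theta$.

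Write $F_x^E$ for the value of $F_x$ along the walk $E$, set to $0$ after $\xi^E$. By (4.2) and Cauchy–Schwarz,
$$\frac{d\langle Z\rangle}{ds}=\frac2{|\mathcal G|^2}\int\Big(\sum_EF_x^E\,(p^E-\tfrac12)\Big)^2d\mu_s\le\frac{CV}{|\mathcal G|}\sum_E(F_x^E)^2\big(\mathrm{Im}\,m_s(z_s^E)+\tfrac12\big).$$
On the part of $[j,j+1]$ before $\xi^E$ we have $\mathcal E\le1$. There,
$$V\int(\mathrm{Im}\,m+\tfrac12)\,ds\le CV^2r(j)+V\eta(j)\le Ce^{-j}.$$
By convexity $L^{d/L}\le1+d$, so
$$e^{(\lambda^2/2-1)l}\le CL^{-3l/(2L)}\le C(d/L)^{3/2}.$$
Combining these bounds with (7.1), (7.2) and (6.5),
$$\operatorname{Var}Z_{j_2}\le Ce^{-j_1}\sum_{l=0}^{L-1}e^{(\lambda^2/2-1)l}\frac{(L/d)^3}{(1+l)^{3/2}}\le Ce^{-A}.\tag{7.3}$$

**Step 3: discarding unwanted walks.** Walks stopped at $x=0$ contribute nothing to $Z_{j_2}$.

Consider next the event $\xi=\kappa\in(j,j+1]$. On $\{\xi>j\}$,
$$x_{\xi\wedge(j+1)}\ge x_j-|M_{\xi\wedge(j+1)}-M_j|,$$
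and this martingale increment has quadratic variation at most $B+1$. Conditional Cauchy–Schwarz, Lemma 5.3(a), (7.1) and (7.2) give
$$\mathbb E[F(\sigma_\xi,x_\xi);\ \xi=\kappa\in(j,j+1]]\le Ce^{-cg_j^2}\Big(\frac{Ld}{1+l}\Big)^{3/2}\le Cd^3\exp\big(-ce^{(d+A)/5}\big).$$
The sum over $d\ge1$ is at most $Ce^{-A}$.

Finally, consider $\xi=j_2$ and $x_{j_2}>A$. The Gaussian factor in $F$ improves the first bound of (7.1), with $d=1$, by a factor $Ce^{-A}$. By (7.2), these walks contribute at most $Ce^{-A}$ in expectation.

By (7.3) and Markov's inequality, with probability at least $1-Ce^{-A}$ these three types do not account for all of $Z_{j_2}$. Then some $E_*\in\mathcal G$ has $\kappa^{E_*}>j_2$ and $x_{j_2}\le A$. Take the first such point, which is $\mathcal F_{j_2}$-measurable. By Lemma 5.3(b),
$$Y_{j_2}(E_*)-Y_{j_1}(E_*)\ge\lambda L-A-C\ge\sqrt2\,\ell_N-C_A .$$

**Step 4: the first and last levels.** We have
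$$\max_{E\in\mathcal G}|Y_{j_1}(E)|\le\max_{E\in\mathcal N_{j_1}}\big(|Y_{j_0}(E)|+R_{j_0,j_1}(E)\big).$$
By (6.2) and Lemma 5.2, this has expectation at most $C_A$. At $E_*$ we have $G_{j_2}\le e^{A/10}$, so Lemma 5.2 also gives
$$\mathbb E\big[\,|H_t(E_*)-Y_{j_2}(E_*)|\ \big|\ \mathcal F_{j_2}\big]\le C_A.$$
Thus
$$\mathbb P\big(\sup H_t<\sqrt2\,\ell_N-y\big)\le Ce^{-A}+C_A/y+o(1).$$
Choose $A$ large, then $y$ and $N$ large. Increasing $y$ covers the finitely many remaining $N$. $\square$

## 8. Proof of Theorem 4

We may assume that $R$ is large. Put $\epsilon=c_1R^{-1/4}$, with $c_1$ a small constant. Consider $z$ with $|\mathrm{Re}\,z-E|\le0.6d$ and $\eta\in[\epsilon d/4,2\epsilon d]$. Comparing partial fraction expansions term by term gives
$$\tilde m_t'(z)=(1+O(\epsilon))\,v/\eta,\qquad v/\eta\asymp\tilde m_t'(E),\qquad v\le C\epsilon\,v_t(E+id),$$
and $p\le C\eta/d^2$ on $\operatorname{supp}\nu_t$. Hence
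$$K_t(z)\asymp\epsilon^2R,\qquad N\eta^2\tilde Q\le C\epsilon^4R\le\tfrac18 .$$

Since $v_t(E)=0$, Lemma 2.1(a) gives $t<8$ and then $\eta_0=\eta+tv\le C\epsilon$. By Lemma 2.1(b),
$$\tilde J:=\exp\int_0^t(v\coth\eta_s-\tilde m')\,ds=\frac{\sinh(\eta+tv)}{\sinh\eta\;(1+t\tilde m_t'(z))}=1+O(\epsilon).$$
In the notation of Section 3, $J_t=\tilde J\exp(-\int\Delta')$ and $\tilde A_t=\log|\tilde J|$. So on $\{\mathcal E(0,t)\le\epsilon\}$ we have $J_t=1+O(\epsilon)$ and $A_t=O(\epsilon)$. There (3.2) reads
$$X_t=O(\epsilon)+J_t^{-1}\int J\,dZ,$$
and the integral has quadratic variation $O(\epsilon)$. By (2.1) and (3.4), for each fixed $x>0$,
$$\mathbb P(|X_t(z)|>x)\le C_xe^{-c_xR^{1/4}}.$$

By Theorem 1 and Cauchy–Schwarz, $\mathbb E[|X|;|X|>x]$ obeys a bound of the same form. Averaging over a circle, so does $\mathbb P(X_t^*(E'+i\epsilon d)>x)$ for $|E'-E|\le d/2$.

A particle within $\eta=\epsilon d$ of $E'$ forces $N\eta^2Q\ge\frac14$ at $E'+i\eta$. By (2.3), $N\eta^2|Q-\tilde Q|\le CX^*$, so it forces $X^*\ge c$. A union bound over $O(1/\epsilon)$ points $E'$ proves the first claim.

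Now let $\theta(0)=0$ and $t<4$. Then $\operatorname{supp}\nu_t=[-\Theta_t,\Theta_t]$, where $\Theta_t=\frac12\sqrt{t(4-t)}+2\arcsin(\sqrt t/2)$ [Bi]. The interval $(\Theta_t,\pi]$ is parametrized by
$$E=\omega+\tfrac t2\cot\tfrac\omega2,\qquad 2\arcsin(\sqrt t/2)<\omega\le\pi .$$
Put $g=4\sin^2\frac\omega2-t=1/\tilde m_t'(E)$. Then
$$d:=E-\Theta_t=\int_0^g\frac{u\,du}{(u+t)^{3/2}(4-t-u)^{1/2}}\ge\frac{g^2}{2(g+t)^{3/2}(4-t)^{1/2}} .$$

Let $d_t=N^{-2/3}t^{1/2}(4-t)^{1/6}$. If $g\le t$, this gives $R\ge c(d/d_t)^{3/2}$. If $g>t$, it gives $R\ge cN$ and $d\ge c\sqrt t$.

Apply the first claim at the distances $d=2^{-j}(\pi-\Theta_t)\ge xd_t$, on both sides of the support. The total probability is at most
$$Ce^{-cx^{3/8}}+C\log(8/t)\,e^{-cN^{1/4}},$$
which gives the second claim. $\square$

## 9. Proof of Corollary 3

(a) By (1.1), the left side equals $(\sup h_t-\inf h_t)/\pi$. We always have $\sup\rho_t\ge1/(2\pi)$. If $\theta(0)=0$ and $t\le1$, then $\Theta_t\le3\sqrt t$, so $\sup\rho_t\ge1/(6\sqrt t)$. Hence Theorem 2 applies with a fixed $\delta$.

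(b) Fix $N$, take $\theta(0)=0$ and $t=\epsilon^2$, and let $\epsilon\to0$. The process $x^\epsilon(s)=\theta(\epsilon^2s)/\epsilon$ has interaction $\epsilon q(\epsilon u)$. This differs from $1/u$ by at most $\epsilon$ when $|\epsilon u|\le\pi$.

Let $x(s)$ be Dyson Brownian motion on the line, started at $0$ and driven by the same noise. Its drift is minus the gradient of a convex function. So $|x^\epsilon(s)-x(s)|\le\epsilon\sqrt N\,s$ until the spread of $x^\epsilon$ reaches $\pi/\epsilon$. Hence $\theta(t)/\sqrt t$ converges in law to $x(1)$, which has the stated density [RV].

The rescaled fixed-point equation converges to $m=-1/(z+m)$, so the rescaled $\nu_t$ converges to $\nu_{sc}$. Also $h_t(\pi)\to0$ in probability. By (1.1), $\frac1\pi\sup\pm h_t$ converges in law to the supremum in (b). The bounds of Theorem 2 are uniform in $t$, so they pass to the limit.

(c) For $N^{-D-1}\le\eta\le D$, the $z$-derivatives, drifts and diffusion coefficients of $X$ and $h$ are bounded by a fixed power of $N$. Apply Theorem 1, and Theorem 2(a) with the maximum principle, on a sufficiently fine grid in $(t,z)$ of polynomial size. Interpolate using (2.1).

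This gives $|X|\le C_D\sqrt{\log N}$ and $|h|\le C_D\log N$ throughout that region for $t\le N^D$, with the required probability. For $t\ge N^{-D}$ and $\eta=N^{-D-1}$ we have $K_t\le C$. Lemma 4.1 then carries the bound on $h$ to the real line. $\square$

## References

[AH] A. Aggarwal, J. Huang, *Edge rigidity of Dyson Brownian motion with general initial data*, Electron. J. Probab. 29 (2024).

[AL] A. Adhikari, B. Landon, *Local law and rigidity for unitary Brownian motion*, Probab. Theory Related Fields 187 (2023).

[AZ] F. Augeri, O. Zeitouni, *Maximum of the characteristic polynomial of random Jacobi matrices*, preprint (2025).

[BF] P. Bourgade, H. Falconet, *Liouville quantum gravity from random matrix dynamics*, arXiv:2206.03029.

[Bi] P. Biane, *Segal–Bargmann transform, functional calculus on matrix spaces and the theory of semi-circular and circular systems*, J. Funct. Anal. 144 (1997).

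[BLZ] P. Bourgade, P. Lopatto, O. Zeitouni, *Optimal rigidity and maximum of the characteristic polynomial of Wigner matrices*, arXiv:2312.13335.

[BMP] P. Bourgade, K. Mody, M. Pain, *Optimal local law and central limit theorem for β-ensembles*, Comm. Math. Phys. 390 (2022).

[Br] M. Bramson, *Maximal displacement of branching Brownian motion*, Comm. Pure Appl. Math. 31 (1978).

[CFLW] T. Claeys, B. Fahs, G. Lambert, C. Webb, *How much can the eigenvalues of a random Hermitian matrix fluctuate?*, Duke Math. J. 170 (2021).

[CiL] G. Cipolloni, B. Landon, *Maximum of the characteristic polynomial of i.i.d. matrices*, arXiv:2405.05045.

[CL] E. Cépa, D. Lépingle, *Brownian particles with electrostatic repulsion on the circle: Dyson's model for unitary random matrices revisited*, ESAIM Probab. Stat. 5 (2001).

[CMN] R. Chhaibi, T. Madaule, J. Najnudel, *On the maximum of the CβE field*, Duke Math. J. 167 (2018).

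[HL] J. Huang, B. Landon, *Rigidity and a mesoscopic central limit theorem for Dyson Brownian motion for general β and potentials*, Probab. Theory Related Fields 175 (2019).

[HX] J. Huang, S. Xu, *Support of Dyson Brownian motion*, arXiv:2609.01770.

[PZ] E. Paquette, O. Zeitouni, *The extremal landscape for the CβE ensemble*, arXiv:2209.06743.

[Ro] M. Roberts, *A simple path to asymptotics for the frontier of a branching Brownian motion*, Ann. Probab. 41 (2013).

[RV] M. Rösler, M. Voit, *Markov processes related with Dunkl operators*, Adv. in Appl. Math. 21 (1998).

[Zh] P. Zhong, *On the free convolution with a free multiplicative analogue of the normal distribution*, J. Theoret. Probab. 28 (2015).
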